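# The sharp tail condition for the Poisson boundary of a group acting on a hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maher and Tiozzo proved that a non-elementary random walk on a Gromov hyperbolic space converges to the Gromov boundary. They identified this boundary with the Poisson boundary for acylindrical actions and measures with finite entropy and finite logarithmic moment. Chawla, Forghani, Frisch and Tiozzo removed the moment condition. We remove the entropy condition, and we determine exactly which bounds on the tail of the step length force the identification. For actions with a WPD element, the bound
$$\mu\{g: d(o,go)>r\}=o\!\left(\frac{\log\log\log r}{\log r}\right)$$
suffices. The same bound with $O$ in place of $o$ does not, even for generating measures on the free group of rank two.

## 1. Introduction

Let a countable group $G$ act by isometries on a separable geodesic Gromov hyperbolic space $X$, not necessarily proper. Fix $o\in X$ and put $|g|=d(o,go)$. Let $\mu$ be a probability measure on $G$ and let $\Gamma_\mu$ be the semigroup generated by its support. The random walk is $w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$.

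The measure $\mu$ is *non-elementary* if $\Gamma_\mu$ contains two loxodromic elements with disjoint fixed sets in $\partial X$. In that case $w_no$ converges almost surely to a point $\xi\in\partial X$, whose law $\nu$ is non-atomic ([MT1, Theorem 1.1]; see also [G]). Convergence needs no assumption on the size of the steps. The remaining question is when $\xi$ captures all the asymptotic behaviour of the walk, that is, when $(\partial X,\nu)$ is the Poisson boundary.

A loxodromic element $h$ is *WPD* [BF] if for every $x\in X$ and $D\ge0$ there is $m\ge1$ such that
$$\{f\in G: d(x,fx)\le D,\ d(h^mx,fh^mx)\le D\}$$
is finite. Conjugates and nonzero powers of WPD elements are WPD. We call $\mu$ a *WPD measure* if it is non-elementary and $\Gamma_\mu$ contains a WPD element. For an acylindrical action, every non-elementary measure is a WPD measure. We call $\mu$ *generating* if $\Gamma_\mu=G$.

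### Previous results

The space $(\partial X,\nu)$ is known to be the Poisson boundary in the following cases.

* **Finite entropy and finite logarithmic moment.** This is due to Kaimanovich [K] for hyperbolic groups. Maher and Tiozzo proved it for acylindrical actions [MT1, Theorem 1.5] and for actions with a WPD element [MT2].
* **Finite entropy alone.** Chawla, Forghani, Frisch and Tiozzo [CFFT, Theorem 1.2] proved this for generating measures and non-elementary actions with a WPD element. It is the strongest general result known to me.
* **Free semigroups.** Here there is no cancellation, and Forghani and Tiozzo [FT1] showed that either finite entropy or finite logarithmic moment suffices.

Some hypothesis is necessary. Chawla and Frisch [CF] constructed measures on the free group whose Poisson boundary is larger than the Gromov boundary, answering a question of Kaimanovich and Vershik. Their theorem comes with no bound on the tail of the measure.

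### New results

A *tail function* is a function $F(r)=\mathbb P(L>r)$, $r\ge0$, where $L$ is a random variable with values in $[0,\infty)$. For independent copies $L_i$ of $L$, put
$$\chi(F)=\liminf_{n\to\infty}\frac1n\log^+\max_{i\le n}L_i .$$
By Kolmogorov's zero-one law this is almost surely a constant in $[0,\infty]$. It is monotone in $F$. Write $F_\mu(r)=\mu\{g:|g|>r\}$.

**Theorem A.** *Let $\mu$ be a WPD measure, of finite or infinite entropy. If $\chi(F_\mu)=0$, then $(\partial X,\nu)$ is the Poisson boundary of $(G,\mu)$.*

**Theorem B.** *Let $F$ be any tail function with $\chi(F)>0$.*

1. *On the free group of rank two, acting on its Cayley tree, there is a generating measure $\mu$ with $F_\mu\le F$ for which the Gromov boundary is not the Poisson boundary.*
2. *For every non-elementary action $G\curvearrowright X$ with a WPD element, there is a WPD measure $\mu$ with $F_\mu\le F$ for which $(\partial X,\nu)$ is not the Poisson boundary. Moreover $\Gamma_\mu$ is a subgroup.*

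So, for every such action, **the bound $F_\mu\le F$ forces the identification for all WPD measures if and only if $\chi(F)=0$.** The threshold can be made explicit.

**Corollary C.** *For a WPD measure, each of the following conditions implies that $(\partial X,\nu)$ is the Poisson boundary:*

1. $\sum_g\mu(g)\log^+|g|<\infty$;
2. $\sum_{|g|\ge16}\mu(g)\,\dfrac{\log|g|}{\log\log|g|}<\infty$;
3. $F_\mu(r)=o\!\left(\dfrac{\log\log\log r}{\log r}\right)$.

*The conclusion can fail if the denominator in (2) is replaced by $(\log\log|g|)^p$, for any $p>1$. It can also fail if (3) is replaced by $F_\mu(r)\le c\log\log\log r/\log r$ for large $r$, for any $c>0$.*

Part (1) already contains [MT1, Theorem 1.5] with the entropy hypothesis deleted. To my knowledge it is new even for free groups. For a mapping class group acting on its curve complex, it covers every non-elementary measure whose steps are bounded in the curve complex.

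Theorem A follows from a single inequality that also contains the theorem of [CFFT]. Put $R_n=\lfloor|w_n|\rfloor$. Let $\rho(\mu)\in[0,\infty]$ be the infimum of those $a>0$ for which there are sets $A_n\subset\mathbb Z_{\ge0}$ with
$$\#A_n\le e^{an}\qquad\text{and}\qquad\mathbb P(R_n\in A_n\text{ infinitely often})>0 .$$
In Section 2 we define a number $\Delta\in[0,\infty]$. It is the information that the Poisson boundary carries about $g_1$ beyond what $\xi$ carries, and it vanishes exactly when $(\partial X,\nu)$ is the Poisson boundary.

**Theorem D.** *For every WPD measure,*
$$\Delta\le\rho(\mu)\le\chi(F_\mu).$$
*If $\mu$ has finite entropy, then $\rho(\mu)=0$.*

Sections 2–4 prove Theorems D and A. Sections 5 and 6 prove Theorem B. Section 7 deduces Corollary C.

## 2. A maximality criterion without finite entropy

In this section $G$ is any countable group and $\mu$ is any probability measure on it. Let $T$ be the shift on the space of increments $(G^{\mathbb N},\mu^{\mathbb N})$. It preserves the measure and is ergodic.

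Let $b$ be the point of the Poisson boundary determined by the path $(w_n)$. Up to null sets, $\sigma(b)$ consists of the events of the path that are invariant under the time shift, and $b=g_1\cdot(b\circ T)$; see [K].

A *$\mu$-boundary* is given by a $\sigma(b)$-measurable random variable $\xi$, with values in a standard Borel $G$-space, such that $\xi=g_1\cdot(\xi\circ T)$. It *is the Poisson boundary* if $\sigma(\xi)=\sigma(b)$ up to null sets. The limit point in $\partial X$ gives a $\mu$-boundary.

Let $\eta$ be either $b$ or $\xi$, and let $\nu_\eta$ be its law. We have $\eta=w_n\cdot(\eta\circ T^n)$, and $\eta\circ T^n$ is independent of $g_1,\dots,g_n$. Hence $g\nu_\eta\ll\nu_\eta$ for $g\in\Gamma_\mu$. Writing $k_\eta(g,\cdot)=d(g\nu_\eta)/d\nu_\eta$, we get, for $h_i\in\operatorname{supp}\mu$,
$$\mathbb P(g_1=h_1,\dots,g_n=h_n\mid\eta)=\mu(h_1)\cdots\mu(h_n)\,k_\eta(h_1\cdots h_n,\eta).\tag{2.1}$$
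In particular,
$$p_n^\eta(g):=\mathbb P(w_n=g\mid\eta)=\mu^{*n}(g)\,k_\eta(g,\eta),$$
and $0<k_\eta(w_n,\eta)<\infty$ almost surely. Define
$$\varphi=\log\frac{k_b(g_1,b)}{k_\xi(g_1,\xi)}.$$
The chain rule $k_\eta(gh,z)=k_\eta(g,z)\,k_\eta(h,g^{-1}z)$ gives
$$\log\frac{p_n^b(w_n)}{p_n^\xi(w_n)}=\log\frac{k_b(w_n,b)}{k_\xi(w_n,\xi)}=\sum_{i=0}^{n-1}\varphi\circ T^i\quad\text{almost surely}.\tag{2.2}$$
Since $\xi$ is a function of $b$, conditioning on $b$ gives
$$\mathbb E e^{-\varphi}=\mathbb E\sum_{g:\,k_b(g,b)>0}\mu(g)\,k_\xi(g,\xi)\le1.\tag{2.3}$$
So the negative part of $\varphi$ is integrable, and we may define $\Delta=\mathbb E\varphi\in(-\infty,\infty]$.

**Proposition 2.1.**

1. *We have $\Delta\ge0$, with equality if and only if $\xi$ gives the Poisson boundary.*
2. *Let $Q_n(\xi)\subset G$ be sets depending measurably on $\xi$, with $\#Q_n(\xi)\le Ce^{an}$ for constants $C$ and $a$. If $\mathbb P(w_n\in Q_n(\xi)\text{ infinitely often})>0$, then $\Delta\le a$.*

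*Proof.* (1) By (2.3), $\Delta\ge\mathbb E(\varphi+e^{-\varphi}-1)$. The integrand is nonnegative and vanishes only where $\varphi=0$. So $\Delta\ge0$, and $\Delta=0$ forces $\varphi=0$ almost surely.

Suppose $\varphi=0$ almost surely. By (2.1) and (2.2), the conditional laws of $(g_1,\dots,g_n)$ given $b$ and given $\xi$ almost surely agree at every atom of the first law. Both are probability measures on a countable set, so they are equal. As $n$ is arbitrary, $\mathbb E(Y\mid b)=\mathbb E(Y\mid\xi)$ for every integrable $Y$. Thus $\sigma(b)=\sigma(\xi)$ up to null sets. The converse is immediate from (2.1).

(2) Suppose $a<a'<\Delta$. Birkhoff's theorem applies to $\varphi$, since its negative part is integrable. As $p_n^b\le1$, equation (2.2) shows that almost surely $p_n^\xi(w_n)\le e^{-a'n}$ for all large $n$. On the other hand, conditioning on $\xi$ gives
$$\mathbb P\big(w_n\in Q_n(\xi),\ p_n^\xi(w_n)\le e^{-a'n}\big)\le Ce^{(a-a')n}.$$
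By the Borel–Cantelli lemma, almost surely $w_n\in Q_n(\xi)$ for only finitely many $n$. ∎

For finite entropy, this is a form of Kaimanovich's criterion [K]. Applying the ergodic theorem to the Radon–Nikodym cocycle is classical; see [K] and especially [FT2]. Here it is applied to the ratio of two cocycles, whose logarithm has a well-defined mean even if both Furstenberg entropies are infinite. It will matter that (2) only requires the walk to lie in $Q_n(\xi)$ along a random, possibly very sparse, sequence of times.

## 3. Shadows with bounded overlap

We return to the hyperbolic setting. Write $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$, and fix $\delta$ such that
$$(x|y)_p\ge\min\{(x|z)_p,(y|z)_p\}-\delta\qquad\text{for all }x,y,z,p\in X.$$
We use standard properties of $\overline X=X\cup\partial X$; see [V]. The space $X$ is dense in $\overline X$, and isometries extend to homeomorphisms. The product $(z|z')_o$ tends to infinity as $z,z'\in X$ tend to the same boundary point, and it stays bounded as they tend to distinct boundary points.

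We also need the following estimate:
$$(p|z)_x\le K,\quad(p|z)_{x'}\le K,\quad|d(p,x)-d(p,x')|\le E\quad\Longrightarrow\quad d(x,x')\le E+2K+2\delta.\tag{3.1}$$
Indeed, $(x|z)_p=d(p,x)-(p|z)_x\ge d(p,x)-K$, and likewise for $x'$. Therefore $(x|x')_p\ge\min\{d(p,x),d(p,x')\}-K-\delta$, which gives (3.1).

The next lemma is a one-sided variant of the "bounded geometry" construction in [MT1, MT2].

**Lemma 3.1.** *Let $\mu$ be a WPD measure. There are $c>0$, $N<\infty$ and open sets $O(g)\subset\partial X$, for $g\in G$, such that:*

1. *$\nu(g^{-1}O(g))\ge c$ for every $g\in G$;*
2. *for every $\zeta\in\partial X$ and every integer $r$, at most $N$ elements $g$ satisfy both $\lfloor|g|\rfloor=r$ and $\zeta\in O(g)$.*

*Proof.* Let $h_1\in\Gamma_\mu$ be WPD, with attracting and repelling points $h_1^+$ and $h_1^-$. The support of $\nu$ is closed and infinite, and $\Gamma_\mu$ maps it into itself. Since $h_1^j\zeta\to h_1^+$ for $\zeta\ne h_1^-$, the support contains $h_1^+$. Choose $f\in\Gamma_\mu$ with $fh_1^+\ne h_1^+$, and put $h_2=fh_1f^{-1}$. Then $h_1$ and $h_2$ are WPD, and their attracting points are distinct points of $\operatorname{supp}\nu$.

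Choose open neighbourhoods $V_i\subset\overline X$ of $h_i^+$ and a constant $K_0$ such that $(z_1|z_2)_o\le K_0$ whenever $z_i\in V_i\cap X$. The orbits of the $h_i$ are quasigeodesics, so after enlarging $K_0$ we also have
$$(o|h_i^jo)_{h_i^mo}\le K_0\qquad\text{for }0\le m\le j .$$
Put $K=K_0+\delta$. By hyperbolicity, for each $g\in G$ there is $i(g)\in\{1,2\}$ with
$$(g^{-1}o|z)_o\le K\qquad\text{for all }z\in V_{i(g)}\cap X.\tag{3.2}$$

Set $D_1=1+2K+2\delta$ and $D=3D_1+2K+2\delta$. By the WPD property there are positive powers $u_i$ of $h_i$ for which the sets
$$\Phi_i=\{f\in G:d(o,fo)\le D,\ d(u_io,fu_io)\le D\}$$
are finite.

Choose open neighbourhoods $W_i\subset V_i$ of $h_i^+$ such that $(z|z')_o\ge|u_i|$ for all $z,z'\in W_i\cap X$. For large $j$, the point $z'=h_i^jo$ lies in $W_i$ and satisfies $(u_io|z')_o\ge|u_i|-K_0$. Hence $(u_io|z)_o\ge|u_i|-K$ for $z\in W_i\cap X$. Equivalently,
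$$(o|z)_{u_io}\le K\qquad\text{for all }z\in W_i\cap X.\tag{3.3}$$
Define $O(g)=g(W_{i(g)}\cap\partial X)$. Property (1) holds because $h_i^+\in\operatorname{supp}\nu$.

For (2), suppose that $i(g)=i(g')=i$, that $\lfloor|g|\rfloor=\lfloor|g'|\rfloor$, and that $O(g)$ meets $O(g')$. The open set $gW_i\cap g'W_i$ then contains a point $z\in X$. By (3.2), both $(o|z)_{go}$ and $(o|z)_{g'o}$ are at most $K$. So (3.1) gives $d(go,g'o)\le D_1$.

Put $x=gu_io$ and $x'=g'u_io$. By (3.3),
$$(go|z)_x\le K,\qquad(go|z)_{x'}\le(g'o|z)_{x'}+D_1\le K+D_1 .$$
Also $|d(go,x)-d(go,x')|\le D_1$, because $d(g'o,x')=d(go,x)$. Now (3.1) gives $d(x,x')\le D$. Thus $g^{-1}g'\in\Phi_i$, and (2) holds with $N=\#\Phi_1+\#\Phi_2$. ∎

## 4. Proof of Theorems D and A

**The inequality $\Delta\le\rho(\mu)$.** Suppose $\#A_n\le e^{an}$ and $q:=\mathbb P(R_n\in A_n\text{ infinitely often})>0$. Put
$$Q_n(\zeta)=\{g:\lfloor|g|\rfloor\in A_n,\ \zeta\in O(g)\}.$$
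By Lemma 3.1(2), $\#Q_n(\zeta)\le Ne^{an}$.

Let $\tau_k$ be the first $n\ge k$ with $R_n\in A_n$. This is a stopping time, and it is finite with probability at least $q$. The strong Markov property and Lemma 3.1(1) give
$$\mathbb P\big(\exists n\ge k:\ w_n\in Q_n(\xi)\big)\ge\mathbb P\big(\tau_k<\infty,\ \xi\in O(w_{\tau_k})\big)\ge cq .$$
Letting $k\to\infty$ and applying Proposition 2.1(2), we get $\Delta\le a$.

**The inequality $\rho(\mu)\le\chi(F_\mu)$.** Let $a>\chi(F_\mu)$. Since $|w_n|\le n\max_{i\le n}|g_i|$, almost surely $|w_n|\le e^{an}-1$ for infinitely many $n$. Take $A_n=\{0,\dots,\lfloor e^{an}\rfloor-1\}$.

Together with Proposition 2.1(1), these two inequalities prove Theorem A.

**Finite entropy implies $\rho(\mu)=0$.** We use the idea from [CFFT] of recording only the rare bad increments. Extend the increments to an independent sequence $(g_i)_{i\in\mathbb Z}$. Define $w_n$ for all $n\in\mathbb Z$ by $w_0=\mathrm{id}$ and $w_n=w_{n-1}g_n$.

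The reflected measure is also non-elementary. So the limits of $w_no$ as $n\to\pm\infty$ exist, are independent and have non-atomic laws. They are therefore almost surely distinct. It follows that the stationary sequence
$$C_i=\sup_{j\le i\le l}\,(w_jo|w_lo)_{w_io}$$
is almost surely finite. (If $j$ or $l$ stays in a bounded range, use $(x|y)_p\le\min\{d(p,x),d(p,y)\}$.)

Fix $K\ge1$. Call step $i$ *good* if $C_{i-1}$, $C_i$ and $|g_i|$ are all at most $K$. Put $S_i=*$ if step $i$ is good, and $S_i=g_i$ otherwise.

Cut the interval $[0,n]$ at both endpoints of every good step in it. Each piece is either a good step or a maximal run of bad steps. If $[t,t']$ is a piece with $t>0$, then $C_t\le K$, and so
$$0\le|w_t|+|w_t^{-1}w_{t'}|-|w_{t'}|\le2K .$$
Let $\Sigma$ be the sum of $|w_t^{-1}w_{t'}|$ over the bad runs $[t,t']$. It is a function of $S_1,\dots,S_n$, and $\Sigma-2Kn\le|w_n|\le\Sigma+Kn$. Hence the Shannon entropies satisfy
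$$H(R_n)\le nH(S_1)+\log(3Kn+2).$$
As $K\to\infty$ we have $\mathbb P(S_1=*)\to1$, while $\mathbb P(S_1=g)\le\mu(g)$ for all $g$. Since $H(\mu)<\infty$, dominated convergence gives $H(S_1)\to0$. Thus $H(R_n)=o(n)$.

For $a>0$, let $A_n=\{r:\mathbb P(R_n=r)\ge e^{-an}\}$. Then $\#A_n\le e^{an}$. By Markov's inequality, $\mathbb P(R_n\notin A_n)\le H(R_n)/(an)\to0$. So $\rho(\mu)=0$, and Theorem D is proved. ∎

## 5. Disjoint paths in a random environment

To prove Theorem B we follow Chawla and Frisch [CF] in two respects. We stop a simple random walk at a random time, which preserves its hitting measure. We also exploit record steps, an idea that goes back to [FHTV] and [EK].

The new ingredient is a stopping rule under which the length of a step is a sparsely sampled function of its own letters. Paths from neighbouring starting points then tend to land at different places along the same ray. For this, the largest of the first $n$ steps only has to be exponential in $n$. This section proves the required statement on $\mathbb Z$.

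### The jumps

We use the greedy Sidon sequence of Mian and Chowla. Let $a_1=1$, and let $a_i$ be the least positive integer not of the form $a_p+a_q-a_r$ with $p,q,r<i$. The sequence is increasing, and $a_i\le(i-1)^3+1\le i^3$. Every nonzero integer is a difference $a_p-a_q$ in at most one way.

For $k\ge0$ let
$$D_k=\{a_i:\ k(k-1)/2<i\le k(k+1)/2\}=\{a_{k,1}<\dots<a_{k,k}\}.$$
In particular $D_0=\emptyset$. Since $k(k+1)/2\le2^k-1$, we have $D_k\subset[k,8^k-1]$. The sets $D_k$ are disjoint and differences are unique, so
$$\#\big((x+D_k)\cap(x'+D_{k'})\big)\le1\qquad\text{whenever }(x,k)\ne(x',k').\tag{5.1}$$

An *environment* is a sequence of digits $\omega\in\{0,1,2\}^{\mathbb Z}$. For $x\in\mathbb Z$ put
$$\ell_k(\omega,x)=9^k+\sum_{j=1}^k3^{j-1}\omega_{x+a_{k,j}}\ \in\ [9^k,\,2\cdot9^k).$$
This is an injective function of the $k$ digits at the positions $x+D_k$.

A *control* of length $n\ge0$ is a sequence $(k_i,z_i)_{1\le i\le n}$ in $\mathbb Z_{\ge0}\times\mathbb Z$. Given a starting point $x_0$, it defines the path
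$$x_i=x_{i-1}+\ell_{k_i}(\omega,x_{i-1})+z_i .$$
We say that step $i$ has *level* $k_i$ and *reads* the positions $x_{i-1}+D_{k_i}$.

The control is *$A$-admissible* if, for every $1\le j\le n$,
$$\max_{i\le j}k_i\ge Aj\qquad\text{and}\qquad\sum_{i\le j}\log\big((1+k_i)(1+|z_i|)\big)\le\frac{Aj}{10}.\tag{5.2}$$
Initial segments of admissible controls are admissible. Let $\Lambda_x(\omega)$ be the set of endpoints of all paths from $x$ with $A$-admissible controls, of any length.

**Lemma 5.1.** *There is $A_0$ such that, for $A\ge A_0$ and independent uniform digits $\omega_j$,*
$$\mathbb P\big(\Lambda_0(\omega)\cap\Lambda_1(\omega)\ne\emptyset\big)\le\frac1{100}.$$

*Proof.* We have
$$\sum_{k\ge0,\ z\in\mathbb Z}(1+k)^{-2}(1+|z|)^{-2}=\frac{\pi^2}6\Big(\frac{\pi^2}3-1\Big)<4 .$$
By (5.2), there are therefore at most $(4e^{A/5})^n$ admissible controls of length $n$.

Suppose that $\Lambda_0$ meets $\Lambda_1$. Choose admissible paths $(x_i)_{i\le n}$ and $(x'_j)_{j\le n'}$, one from $0$ and one from $1$, with a common endpoint and with $q=n+n'$ minimal. Then $q\ge1$, and
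$$x_n=x'_{n'},\qquad x_i\ne x'_j\quad\text{for all }i<n,\ j<n'.\tag{5.3}$$

We now fix the two controls and bound the probability of (5.3). Let $k$ be the largest level in either control. By (5.2), $k\ge Aq/2$. After exchanging the names of the paths if necessary, $k$ occurs in the unprimed control, for the first time at index $p$. We reveal the digits in stages.

*Stage 1.* Follow the whole primed path and the first $p-1$ steps of the unprimed path, revealing the digits that they read. If $x_{p-1}=x'_j$ for some $j<n'$, then (5.3) fails, so assume otherwise.

Every step followed so far has either a different starting point or a different level from step $p$. By (5.1), at most $q$ positions of $x_{p-1}+D_k$ have been revealed. Let $V$ be the union of $x_{p-1}+D_k$ with the set of revealed positions. Then $\#V\le qk$. Both $V$ and the target $x'_{n'}$ are now known.

*Stage 2.* Reveal the remaining digits in $V$. At least $k-q$ of the digits that determine step $p$ are fresh. So, conditionally on Stage 1, $x_p$ takes any given value with probability at most $3^{q-k}$. Conditionally on both stages, the digits outside $V$ are independent and uniform.

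*The remaining steps.* Regard $V$ and $x'_{n'}$ as fixed. For $y\in\mathbb Z$, consider the path from $y$ with control $(k_i,z_i)_{p<i\le n}$. Let $H_y$ be the event that this path either reads a position in $V$ or ends at $x'_{n'}$. Then (5.3) implies $H_{x_p}$.

The event $H_y$ depends only on the digits outside $V$, since it can be decided by following the path until it first tries to read in $V$. Its conditional probability given both stages therefore equals its probability $\pi(y)$ in a completely fresh environment.

In a fresh environment, run the same control from $0$. Let $J$ be the set of positions it reads and let $Y$ be its endpoint. Then $\#J\le qk$. By translation invariance,
$$\sum_{y\in\mathbb Z}\pi(y)=\mathbb E\,\#\{y:\ (y+J)\cap V\ne\emptyset\ \text{ or }\ y+Y=x'_{n'}\}\le(qk)^2+1 .$$
The function $\pi$ depends only on Stage 1. Hence (5.3) has probability at most $3^{q-k}((qk)^2+1)$.

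If $A\ge8$, then $q\le k/4$, and this bound is at most $3^{-3k/4}(k^4+1)$. Now $3^{3/4}>2$ and $k\ge A/2$. So for large $A$ the bound is at most $2^{-k}\le2^{-Aq/2}$. Summing over pairs of controls gives
$$\mathbb P(\Lambda_0\cap\Lambda_1\ne\emptyset)\le\sum_{q\ge1}(q+1)\big(4e^{A/5}\,2^{-A/2}\big)^q .$$
This tends to $0$ as $A\to\infty$, because $1/5<(\log2)/2$. ∎

## 6. Proof of Theorem B

Fix a tail function $F$ with $\chi(F)>0$. Note that $F(r)>0$ for all $r$.

### 6.1. The distribution of levels

**Lemma 6.1.** *There are an integer $m\ge1$, a number $A\ge A_0$ and a random variable $K$ with values in $\mathbb Z_{\ge0}$ such that:*

1. $\mathbb P(K=0)>0$;
2. *$\mathbb P(2\cdot9^K>r)\le mF(r)$ for all $r\ge2$;*
3. *for independent copies $K_i$ of $K$, we have $\mathbb P(\max_{i\le j}K_i\ge Aj\text{ for all }j\ge1)\ge1-\frac1{200}$;*
4. $\mathbb E\log(1+K)+5\le A/2000$.

*Proof.* Let $U_1,U_2,\dots$ be independent and uniform on $(0,1)$. Put $Q(u)=\inf\{r\ge0:F(r)\le u\}$, so that $Q(U_i)$ has tail function $F$. Define the non-increasing function
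$$\psi(u)=\Big\lfloor\min\big\{\log_9^+(Q(u)/2),\ u^{-2}-1\big\}\Big\rfloor .$$
Let $U_n^*=\min_{i\le n}U_i$. Since $\mathbb P(U_n^*>n^{-1/2})\le e^{-\sqrt n}$, almost surely $(U_n^*)^{-2}\ge n$ for all large $n$. Also $Q(U_n^*)=\max_{i\le n}Q(U_i)$, and $\chi(F)>0$. So there is a constant $\varepsilon>0$ such that almost surely $\psi(U_n^*)\ge\varepsilon n$ for all large $n$.

Take $K=\psi(U_m^*)$ and $A=\varepsilon m$. Property (1) holds because $\psi$ vanishes near $1$. Property (2) follows from $2\cdot9^{\psi(u)}\le\max\{2,Q(u)\}$.

Realize the $K_i$ using consecutive blocks of $m$ uniform variables. Then $\max_{i\le j}K_i=\psi(U^*_{mj})$, so (3) holds for large $m$. Finally,
$$\mathbb E\log(1+K)\le-2\,\mathbb E\log U_m^*=2\sum_{i=1}^m\frac1i=o(m).$$
So (4) and the inequality $A\ge A_0$ also hold for large $m$. ∎

### 6.2. The measure

Let $\mathbb F$ be the free group of rank two, and identify $\partial\mathbb F$ with the set of infinite reduced words. Simple random walk converges to a point of $\partial\mathbb F$. In this section $\nu$ denotes its law, which gives mass $\frac14\,3^{1-r}$ to each cylinder of length $r\ge1$. For each of the four letters $s$,
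$$\tfrac13\,\nu\le s\nu\le3\,\nu.\tag{6.1}$$

For each letter $s$, label the three letters other than $s^{-1}$ by $0,1,2$. For a reduced word $v$, let $t_j(v)$ be the label of its $(j+1)$-st letter relative to its $j$-th letter. Under $\nu$, the digits $t_1,t_2,\dots$ are independent and uniform.

For a finite or infinite reduced word $v$ of length at least $8^k$, put
$$\ell_k(v)=9^k+\sum_{j=1}^k3^{j-1}t_{a_{k,j}}(v).$$
This depends only on the first $8^k$ letters of $v$. Let
$$\mathcal C_k=\{g\in\mathbb F:\ |g|\ge8^k,\ |g|=\ell_k(g)\}.$$
Every infinite reduced word has a prefix in $\mathcal C_k$. Simple random walk visits every prefix of its limit, so it almost surely hits $\mathcal C_k$. Let $\mu_k$ be the law of the first point of $\mathcal C_k$ that it visits. Then $\mu_0$ is uniform on the four letters, and $9^k\le|g|<2\cdot9^k$ on the support of $\mu_k$.

With $K$, $m$ and $A$ as in Lemma 6.1, define
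$$\lambda=\sum_{k\ge0}\mathbb P(K=k)\,\mu_k,\qquad\mu=(1-\alpha)\,\delta_{\mathrm{id}}+\alpha\lambda,\qquad\alpha=\min\{1/m,\ F(2)\}.$$
By Lemma 6.1(1), $\mu$ is generating. By Lemma 6.1(2), $F_\mu(r)\le F(r)$ for $r\ge2$. For $r<2$ we have $F_\mu(r)\le\alpha\le F(r)$.

Iterating the stopping rule realizes the $\lambda$-walk as a subsequence of simple random walk. Hence both $\lambda$ and $\mu$ have hitting measure $\nu$. They also have the same harmonic functions.

Suppose that $(\partial\mathbb F,\nu)$ were the Poisson boundary of $\mu$. Then every harmonic function $u:\mathbb F\to[0,1]$ would have the form $u(g)=\int f\,d(g\nu)$ with $f\ge0$. By (6.1), it would satisfy
$$u(s)\ge\tfrac13\,u(\mathrm{id})\qquad\text{for every letter }s.\tag{6.2}$$
We construct a harmonic function that violates (6.2).

### 6.3. The walk follows an admissible path

Let $(K_i,g_i)$ be independent pairs, where $K_i$ is distributed as $K$ and, given $K_i$, the element $g_i$ has law $\mu_{K_i}$. Let $v_n=v_0g_1\cdots g_n$ be the $\lambda$-walk from $v_0$. Its limit $\xi$ has law $v_0\nu$.

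Define an environment $\omega$ by $\omega_j=t_j(\xi)$ for $j\ge1$. For $j\le0$, use auxiliary independent uniform digits. Put
$$d_n=d\big(v_n,[\mathrm{id},\xi)\big),\qquad x_n=|v_n|-2d_n .$$
Thus $x_n$ is the value at $v_n$ of the Busemann function that increases by one along each edge directed towards $\xi$.

**Lemma 6.2.** *For every $v_0$ there is an event of probability at least $0.99$ on which the following holds: if $d_0=0$, then $x_n\in\Lambda_{x_0}(\omega)$ for all $n$.*

*Proof.* Define
$$Z_i=x_i-x_{i-1}-\ell_{K_i}(\omega,x_{i-1}).$$
Then $(x_i)$ is the path with control $(K_i,Z_i)$, and we must check (5.2).

Put $\xi_i=v_i^{-1}\xi$. It has law $\nu$ and is independent of the first $i$ pairs. Let $c_i$ be the length of the common prefix of $g_i^{-1}$ and $\xi_i$. The sequence $(K_i,c_i)$ is stationary, and
$$\mathbb Ec_i\le\sum_{r\ge1}\tfrac14\,3^{1-r}=\tfrac38 .$$
Geometrically, $c_i=d(v_i,[v_{i-1},\xi))$. So $g_i$ and $\xi_{i-1}$ have a common prefix of length $|g_i|-c_i$, and
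$$x_i-x_{i-1}=|g_i|-2c_i .$$

Let $y_i=\min\{d_{i-1},|g_i|\}$. Consider the point of $[v_{i-1},\xi)$ at distance $|g_i|$ from $v_{i-1}$. It is at distance $d_{i-1}-y_i$ from $[\mathrm{id},\xi)$ and at distance $2c_i$ from $v_i$. Hence $d_i\le d_{i-1}-y_i+2c_i$. If $d_0=0$, summing gives
$$\sum_{i\le j}y_i\le2\sum_{i\le j}c_i\qquad\text{for all }j.\tag{6.3}$$

We claim that
$$\log(1+|Z_i|)\le4(c_i+y_i).\tag{6.4}$$
Write $k=K_i$. There are three cases.

* **$k=0$.** Then $|g_i|=1=\ell_0(\omega,x_{i-1})$. So $Z_i=-2c_i$, and (6.4) holds.

* **$k\ge1$, $c_i<k$ and $d_{i-1}<k$.** The words $g_i$ and $\xi_{i-1}$ share a prefix of length at least $9^k-k\ge8^k$. So $|g_i|=\ell_k(g_i)=\ell_k(\xi_{i-1})$. For $p>d_{i-1}$, the $p$-th letter of $\xi_{i-1}$ is the $(x_{i-1}+p)$-th letter of $\xi$. Since $\min D_k\ge k>d_{i-1}$, we get $\ell_k(\xi_{i-1})=\ell_k(\omega,x_{i-1})$. Again $Z_i=-2c_i$.

* **$k\ge1$, and $c_i\ge k$ or $d_{i-1}\ge k$.** Since $|g_i|\ge k$, we have $k\le c_i+y_i$. Also $|x_i-x_{i-1}|\le|g_i|$, so $1+|Z_i|\le4\cdot9^k\le e^{4k}$. This gives (6.4).

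If $d_0=0$, then (6.3) and (6.4) give, for all $j$,
$$\sum_{i\le j}\log\big((1+K_i)(1+|Z_i|)\big)\le\sum_{i\le j}\big(\log(1+K_i)+12c_i\big).$$
The summands on the right form a nonnegative stationary sequence. By Lemma 6.1(4), their mean is at most $A/2000$. By the maximal ergodic inequality, with probability at least $1-\frac1{200}$ the right side is at most $Aj/10$ for all $j$. Intersecting this event with the event in Lemma 6.1(3) proves the lemma. ∎

### 6.4. Proof of part (1)

Let $\mathcal E$ be the event that $x_n\in\Lambda_0(\omega)$ for all large $n$. Let $u(v)$ be its probability when $v_0=v$.

For each fixed value of the auxiliary digits, $\mathcal E$ is an event of the path $(v_n)$ that is invariant under the time shift. By the Markov property, $u$ is $\lambda$-harmonic, and hence $\mu$-harmonic.

If $v_0=\mathrm{id}$, then $d_0=x_0=0$. So Lemma 6.2 gives $u(\mathrm{id})\ge0.99$.

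Now let $v_0=s$ be a letter. With probability $3/4$ the word $\xi$ begins with $s$, and then $d_0=0$ and $x_0=1$. By Lemma 6.2, with probability at least $0.74$ we have $x_n\in\Lambda_1(\omega)$ for all $n$.

By (6.1), the law of $\omega$ is at most three times the uniform product measure. So by Lemma 5.1, the sets $\Lambda_0(\omega)$ and $\Lambda_1(\omega)$ meet with probability at most $0.03$. Therefore
$$u(s)\le0.26+0.03<0.33\le\tfrac13\,u(\mathrm{id}).$$
This violates (6.2), and part (1) follows.

### 6.5. Proof of part (2)

Let $h\in G$ be a WPD element. Since the action is non-elementary, there is a loxodromic $h'$ whose fixed set is disjoint from that of $h$. By the standard ping-pong argument, high powers of $h$ and $h'$ freely generate a subgroup $\mathbb F$ whose orbit map to $X$ is a quasi-isometric embedding. This map extends to an equivariant continuous map $\partial\mathbb F\to\partial X$.

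Choose $C\ge1$ with $d(o,go)\le C|g|_{\mathbb F}$ for all $g\in\mathbb F$. The tail function $r\mapsto F(Cr)$ has the same value of $\chi$ as $F$. Apply part (1) to it, and regard the resulting measure $\mu$ as a measure on $G$.

Then $\Gamma_\mu=\mathbb F$, the measure $\mu$ is a WPD measure, and $F_\mu\le F$ for the metric of $X$. The limit in $\partial X$ is a function of the limit in $\partial\mathbb F$. So it too generates a proper sub-$\sigma$-field of $\sigma(b)$. ∎

## 7. The explicit threshold

The following lemma is a special case of classical results on the lower envelope of partial maxima. We include a proof.

**Lemma 7.1.** *Let $F$ be a tail function, and put $f(t)=F(e^t)$.*

1. *If $\liminf_{t\to\infty}tf(t)<\infty$, then $\chi(F)=0$.*
2. *In general,*
$$\liminf_{t\to\infty}\frac{tf(t)}{\log\log t}\le\chi(F)\le\limsup_{t\to\infty}\frac{tf(t)}{\log\log t}.$$

*Proof.* Put $Y_i=\log^+L_i$ and $M_n=\max_{i\le n}Y_i$. Then $\mathbb P(Y_i>t)=f(t)$ for $t\ge0$.

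(1) Take $t_j\to\infty$ with $t_jf(t_j)\le C$. For $\varepsilon>0$, let $n_j=\lceil t_j/\varepsilon\rceil$. Then, for large $j$,
$$\mathbb P(M_{n_j}\le\varepsilon n_j)\ge(1-C/t_j)^{n_j}\longrightarrow e^{-C/\varepsilon}>0 .$$
So with positive probability $M_n\le\varepsilon n$ infinitely often. Hence $\chi(F)\le\varepsilon$.

(2) Suppose that the upper limit is less than $\kappa$, and let $a>\kappa$. Put $n_k=k^{3k}$. Since $\log\log(an_k)\sim\log k$, we have $n_kf(an_k)\le(\kappa/a)\log k$ for large $k$. Therefore, for large $k$,
$$\mathbb P(M_{n_{k-1}}>an_k)\le k^{-3}\log k,\qquad\mathbb P\Big(\max_{n_{k-1}<i\le n_k}Y_i\le an_k\Big)\ge\frac1k .$$
The events in the second estimate are independent. By the two Borel–Cantelli lemmas, almost surely $M_{n_k}\le an_k$ infinitely often. So $\chi(F)\le a$.

Now suppose that the lower limit exceeds $\kappa$, and let $0<a<\kappa$. Choose $\theta>1$ with $a\theta<\kappa$, and put $n_k=\lfloor\theta^k\rfloor$. For large $k$,
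$$\mathbb P(M_{n_k}\le an_{k+1})\le\exp\big(-n_kf(an_{k+1})\big)\le k^{-\kappa/(a\theta)} .$$
This is summable. So almost surely $M_n>an$ for all large $n$, and $\chi(F)\ge a$. ∎

*Proof of Corollary C.* Put $f(t)=F_\mu(e^t)$. The derivative of $t/(\log t)^p$ is asymptotic to $(\log t)^{-p}$. Hence
$$\sum_{|g|\ge16}\mu(g)\frac{\log|g|}{(\log\log|g|)^p}<\infty\quad\Longleftrightarrow\quad\int_3^\infty\frac{f(t)}{(\log t)^p}\,dt<\infty .\tag{7.1}$$
Condition (1) implies condition (2). By (7.1) with $p=1$, condition (2) forces $\liminf tf(t)=0$. Condition (3) says that $tf(t)/\log\log t\to0$. In each case Lemma 7.1 gives $\chi(F_\mu)=0$, and Theorem A applies.

For sharpness, fix $c>0$ and take a tail function $F$ equal to $c\log\log\log r/\log r$ for large $r$. Lemma 7.1(2) gives $\chi(F)=c$. So Theorem B provides counterexamples with $F_\mu\le F$. For these measures, the integral in (7.1) converges for every $p>1$. ∎
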